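\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{The secrecy function of unimodular lattices and theta functions of signature $(n,n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2010, Belfiore and Sol\'e conjectured that the secrecy function of a unimodular lattice takes its maximum at the symmetry point $y=1$. We prove this up to a factor $1.0252^n$ for every unimodular lattice of rank $n$. We also show that the conjecture holds exactly once $\lceil n/3\rceil$ copies of $E_8$ are added to the lattice. The conjecture itself remains open. The central step is a concavity property of a variational problem attached to Siegel's theta function of signature $(n,n)$, which we compare with the behavior of that function at a cusp.
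\end{abstract}

\maketitle

\section{Introduction}

The \emph{theta function} of a lattice $\Lambda\subset\R^n$ of full rank is the series
\[
\Theta_\Lambda(y)\coloneqq\sum_{x\in\Lambda}e^{-\pi y|x|^2}\qquad(y>0).
\]
We write $\theta\coloneqq\Theta_\Z$. If $\Lambda$ has covolume $1$ and $\Lambda^*$ denotes its dual, Poisson summation gives
\begin{equation}\label{eq:Poisson}
\Theta_\Lambda(y)=y^{-n/2}\,\Theta_{\Lambda^*}(1/y).
\end{equation}
The lattice is called \emph{unimodular} if $\Lambda=\Lambda^*$. In that case the quotient
\[
\Xi_\Lambda(y)\coloneqq\frac{\theta(y)^n}{\Theta_\Lambda(y)}
\]
is invariant under $y\mapsto1/y$. It is known as the \emph{secrecy function}. Its supremum, the \emph{secrecy gain}, measures the advantage of $\Lambda$ over $\Z^n$ as a code for the Gaussian wiretap channel.

Belfiore and Sol\'e \cite{BS} conjectured that
\begin{equation}\label{eq:BS}
\Xi_\Lambda(y)\le\Xi_\Lambda(1)\qquad(y>0)
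\end{equation}
for every unimodular lattice. Ernvall-Hyt\"onen \cite{EH} verified this for the known extremal even lattices, and Lin--Oggier \cite{LO} treated small ranks. See also Pinchak--Sethuraman \cite{PS}. The analogue for $\ell$-modular lattices is false \cite{EHS}. These verifications write $1/\Xi_\Lambda$ as a polynomial of degree at most $n/8$ in a modular function. They require information on its coefficients, which is not available for a general lattice of large rank.

Our main result applies to all unimodular lattices. Put
\[
H\coloneqq\frac{4\pi}{4\pi-1}=1.086457\ldots,\qquad
\gamma(y)\coloneqq\min\{y^{1/4},H\}\,\frac{\theta(y)}{\theta(1)}\quad(y\ge1).
\]
For comparison, $\theta(1)=1.086434\ldots$.

\begin{theorem}\label{thm:main}
Let $\Lambda$ be a unimodular lattice of rank $n$.
\begin{itemize}
\item[$(1)$] For $y\ge1$ we have $\Xi_\Lambda(y)\le\gamma(y)^n\,\Xi_\Lambda(1)$. In particular,
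\[
\Xi_\Lambda(1)\le\sup_{y>0}\Xi_\Lambda(y)\le1.0252^n\;\Xi_\Lambda(1).
\]
\item[$(2)$] If $k\ge n/3$, then $\Lambda\oplus E_8^{\oplus k}$ satisfies \eqref{eq:BS}, with equality only at $y=1$.
\end{itemize}
\end{theorem}

This falls short of \eqref{eq:BS}, which is the first assertion with $\gamma$ replaced by $1$. The loss is concentrated around $y=1.39$. Indeed, $\gamma(y)=1+O((y-1)^2)$ near $y=1$, and $\gamma(\infty)<1.00003$.

Letting $y\to\infty$ in \eqref{eq:BS} gives $\Theta_\Lambda(1)\le\theta(1)^n$, so any result of this kind must include a bound for $\Theta_\Lambda(1)$. A lattice is \emph{stable} if it has covolume $1$ and each of its nonzero sublattices has covolume at least $1$ in its span. Unimodular lattices are stable. Regev and Stephens-Davidowitz \cite{RS24} asked whether $\Theta_\Lambda\le\theta^n$ for all stable lattices. They proved this for very small and very large $y$, while at $y=1$ their reverse Minkowski theorem gives $(\log n)^{O(n)}$. Kominers proved the inequality for unimodular lattices of rank at most $32$ \cite{K1} and for lattices from binary self-dual codes \cite{K2}. Shi--Dai--Sol\'e \cite{SDS} proved it for extremal unimodular lattices.

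\textbf{Our first task is to bound $\Theta_\Lambda(1)$ by $H^n$.} The argument deforms the lattice, so it has to be carried out for all stable lattices.

\begin{theorem}\label{thm:mass}
For a stable lattice $\Lambda$ of rank $n$ and $y\ge1$, we have
\[
\Theta_\Lambda(y)\le\Bigl(1+\frac{e^{-\pi(y-1)}}{4\pi-1}\Bigr)^n.
\]
\end{theorem}

The idea comes from the inequality $\E X^2\ge\E|X|$ for an integer-valued random variable. For a discrete Gaussian on $\Z$, the left side is a derivative of $\theta$ and the right side is a derivative of order $1/2$. We obtain an inequality between these two derivatives in rank $n$ (Theorem~\ref{thm:half}) from Siegel's theta function for the indefinite lattice $\Lambda\oplus\Lambda^*$. That function is periodic in a real variable $\xi$, and it defines a variational problem whose value is semiconcave in $\xi$. Periodicity and semiconcavity bound the slope of the value at the cusp $\xi=0$. A direct estimate at the cusp then produces the derivative of order $1/2$.

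\textbf{Our second task is to control $\Theta_\Lambda$ near $y=1$.} For this we prove that $\log\Theta_\Lambda$ is a convex function of $\log y$. For $\Lambda=\Z$ this is due to Faulhuber--Steinerberger \cite{FS}.

Two ingredients come from earlier work. The positivity of fourth cumulants (Lemma~\ref{lem:cumulant}) is obtained by the duplication argument of Regev--Stephens-Davidowitz \cite{RS17}, which goes back to Riemann's theta relations and to Ginibre \cite{Gi}. The use of an extremal stable lattice together with the canonical filtration follows Shapira--Weiss \cite{SW} and \cite{RS24}.

In Section~\ref{sec:lattices} we collect the facts on positive definite theta functions, including the convexity. Section~\ref{sec:indefinite} introduces the theta function of signature $(n,n)$ and its variational problem. Section~\ref{sec:cusp} contains the comparison at the cusp. Both theorems are proved in Section~\ref{sec:secrecy}.

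\section{Theta functions of positive definite lattices}\label{sec:lattices}

Let $\calP$ be the cone of positive definite symmetric $n\times n$ matrices. We write $Y[x]={}^txYx$, and $|A|$ denotes the Hilbert--Schmidt norm. For $Y\in\calP$, set
\[
\Theta_\Lambda(Y)\coloneqq\sum_{x\in\Lambda}e^{-\pi Y[x]}.
\]
A \emph{discrete Gaussian} is a random vector in a lattice whose law is proportional to the terms of such a series.

\begin{lemma}\label{lem:crude}
Suppose that all nonzero vectors of $\Lambda$ have length at least $m$. If $Y\in\calP$ has eigenvalues $y_1,\dots,y_n$, then $\Theta_\Lambda(Y)\le\prod_i\theta(m^2y_i/4n)$.
\end{lemma}

\begin{proof}
In an orthonormal eigenbasis of $Y$, tile $\R^n$ by half-open cubes of side $m/\sqrt n$ centered at the points $mj/\sqrt n$ with $j\in\Z^n$. Each cube contains at most one lattice point. On the cube indexed by $j$ we have $|x_i|\ge m|j_i|/(2\sqrt n)$ for all $i$.
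\end{proof}

The fourth cumulant of a symmetric random vector $X$ is a symmetric tensor. We regard it as a linear functional $\kappa$ on quartic forms, so that $\kappa(l_1l_2l_3l_4)$ is the joint cumulant of $l_1(X),\dots,l_4(X)$ for linear forms $l_i$. For quadratic forms $q$ and $q'$, the covariance of $q(X)$ and $q'(X)$ is $\kappa(qq')$ plus the terms given by Wick's formula.

\begin{lemma}\label{lem:cumulant}
For a linear image of a discrete Gaussian, we have $\kappa(q^2)\ge0$ for every real quadratic form $q$.
\end{lemma}

\begin{proof}
It is enough to treat a discrete Gaussian $X$ on a lattice $\Lambda$. Let $X'$ be an independent copy and put $U_\pm=X\pm X'$. The pair $(U_+,U_-)$ ranges over all pairs of vectors of $\Lambda$ that are congruent modulo $2\Lambda$, with weight $e^{-\pi Y[U_+]/2}e^{-\pi Y[U_-]/2}$. Given their common class $c$, the vectors $U_+$ and $U_-$ are therefore independent and identically distributed. Since they are also uncorrelated, the Wick terms vanish, and
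\[
2\kappa(q^2)=\Cov(q(U_+),q(U_-))=\Var\bigl(\E[q(U_+)\mid c]\bigr)\ge0.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:convex}
For every lattice $\Lambda$, the function $s\mapsto\log\Theta_\Lambda(e^s)$ is convex.
\end{proposition}

\begin{proof}
Fix $s$, put $L=\sqrt{2\pi e^s}\,\Lambda$, and let $X\in L$ have law proportional to $e^{-|x|^2/2}$. The second derivative at $s$ equals $\frac14\Var|X|^2-\frac12V$, where $V\coloneqq\E|X|^2$.

Let $\Gamma=2\pi L^*$, and on $\R^n/\Gamma$ define
\[
\psi(x)\coloneqq\sum_{v\in\Gamma}e^{-|x-v|^2}=\mathrm{const}\cdot\sum_{k\in L}e^{-|k|^2/4}e^{ik\cdot x},\qquad g\coloneqq\log\psi.
\]
Let $\nu$ be the probability measure proportional to $\psi^2\,\dd x$. Parseval's identity gives
\[
\E_\nu|\nabla g|^2=V,\qquad\Var_\nu(\Delta\psi/\psi)=\Var|X|^2.
\]
Put $W\coloneqq\E_\nu|\nabla^2g|^2$. Expanding $\psi^2$ shows that $\nu$ is a mixture of the images of the Gaussians with covariance $I/4$ and means $v/2$, where $v\in\Gamma$. As $g$ is even and periodic, $\nabla g$ is odd about each $v/2$. It thus has mean zero under each of these Gaussians, and the Gaussian Poincar\'e inequality yields $W\ge4V$.

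The operator $\calL=\Delta+2\nabla g\cdot\nabla$ is symmetric with respect to $\nu$. Put $T\coloneqq-2\,\E_\nu\nabla^2g[\nabla g]$. The integrated Bochner formula (see \cite{BGL}) and an integration by parts give
\[
\E_\nu(\calL g)^2=W+T,\qquad\E_\nu\bigl(|\nabla g|^2\calL g\bigr)=T.
\]
The function $g(x)+|x|^2$ is convex, being the logarithm of a sum of exponentials of affine functions. Hence $T\le4V\le W$. Since $\Delta\psi/\psi=\calL g-|\nabla g|^2$ and $\E_\nu\calL g=0$, the covariance of $\Delta\psi/\psi$ and $\calL g$ equals $W$. By the Cauchy--Schwarz inequality,
\[
\Var|X|^2\ge\frac{W^2}{W+T}\ge\frac W2\ge2V.\qedhere
\]
\end{proof}

\section{A theta function of signature $(n,n)$}\label{sec:indefinite}

In this section and the next, $L\subset\R^n$ is a fixed lattice of covolume $(2\pi b)^{n/2}$, where $b>0$. We put
\[
\vartheta(Y)\coloneqq\sum_{v\in L}e^{-Y[v]/2},\qquad
h\coloneqq\vartheta(I)^{1/n},\qquad
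\omega\coloneqq\frac h{\sqrt b},\qquad
u\coloneqq\frac1{n\,\vartheta(I)}\sum_{v\in L}|v|^2e^{-|v|^2/2}.
\]

\subsection{The function $F$ and its moments}

\begin{definition}
For $\sigma\in\calP$ and $\xi\in\R$, we define
\begin{align}
F(\sigma,\xi)&\coloneqq b^{-n/2}\sum_{k\in2\pi L^*}\sum_{v\in L}\exp\Bigl(-\tfrac12\sigma[k]+i\xi\,k\cdot v-\tfrac12|v|^2\Bigr)\label{eq:F1}\\
&\phantom{:}=(\det\sigma)^{-1/2}\sum_{x,v\in L}\exp\Bigl(-\tfrac12\sigma^{-1}[x+\xi v]-\tfrac12|v|^2\Bigr).\label{eq:F2}
\end{align}
\end{definition}

The two expressions agree by Poisson summation. The first is a theta series of Siegel's type for the quadratic form $k\cdot v$ of signature $(n,n)$. It shows that $F$ has period $1$ in $\xi$ and that $F(\sigma,0)$ decreases as $\sigma$ increases. The second has positive terms. Keeping only those with $v=0$ gives the lower bound in
\begin{equation}\label{eq:Fbounds}
b^{-n/2}\le F(\sigma,\xi)\le F(\sigma,0).
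\end{equation}
We set $f\coloneqq\log F$.

Write $p=ik$, so that the exponent in \eqref{eq:F1} is $\frac12\sigma[p]+\xi\,p\cdot v-\frac12|v|^2$. For a function $A(p,v)$, let $\langle A\rangle$ be its average against the terms of \eqref{eq:F1}, normalized by $\langle1\rangle=1$. These weights are complex. However, Poisson summation gives
\[
\langle e^{a\cdot p+a'\cdot v}\rangle=e^{-\sigma^{-1}[a]/2}\;\E\,e^{a\cdot w+a'\cdot v},\qquad w=-\sigma^{-1}(x+\xi v),
\]
where $(x,v)$ is the discrete Gaussian defined by \eqref{eq:F2}. Thus all moments of $(p,v)$ are real, and its fourth cumulant $\kappa$ is that of $(w,v)$. In particular, Lemma~\ref{lem:cumulant} applies to $\kappa$.

We put $M\coloneqq\langle p\,{}^tp\rangle=2\nabla_\sigma f$.

\subsection{Extremal paths}

Fix $0<\ep<1$. A smooth path $\sigma(s)$ in $\{\sigma\ge\ep I\}$ is called \emph{increasing} if $\dot\sigma\in\calP$ for all $s$. Its \emph{$\xi$-length} is
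\[
\int\bigl(F(\sigma,\xi)\det\dot\sigma\bigr)^{1/n}\,\dd s.
\]

\begin{definition}
An \emph{extremal} is a solution $(\sigma,P)$ on $0\le s\le1$ of
\begin{equation}\label{eq:ODE}
\dot\sigma=P^{-1},\qquad\dot P=\tfrac12M(\sigma,\xi),\qquad\sigma(0)=\ep I,\quad P(0)\in\calP.
\end{equation}
\end{definition}

Along a solution, $\log\det P$ and $f$ have the same derivative, so $F\det\dot\sigma$ is constant. On $\{\sigma\ge\ep I\}$, the matrix $M$ is bounded and $F$ lies between two positive constants. Hence $P$ stays bounded and $\det P$ stays away from $0$. Every $P(0)\in\calP$ therefore determines an extremal, and this extremal is real analytic in $s$.

The following inequality is the heart of the proof.

\begin{lemma}\label{lem:key}
Let $(\sigma,P)$ be an extremal, $\eta(s)$ a smooth path of symmetric matrices, and $\zeta\in\R$. Put
\[
z=\zeta v+\tfrac12\eta p,\qquad
Z=\langle z\,{}^tz\rangle,\qquad
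J=P^{-1/2}\langle p\,{}^tz\rangle P^{1/2},\qquad
D=P^{1/2}\dot\eta P^{1/2}.
\]
Let $\Hess f(\eta,\zeta)$ denote the second derivative of $f$ in the direction $(\eta,\zeta)$. Then
\[
\Hess f(\eta,\zeta)-|D|^2+|J+D|^2\le2\,\frac{\dd}{\dd s}\tr(PZ).
\]
\end{lemma}

\begin{proof}
Differentiation in the direction $(\eta,\zeta)$ multiplies the terms of \eqref{eq:F1} by $p\cdot z$. Therefore
\[
\Hess f(\eta,\zeta)=\langle(p\cdot z)^2\rangle-\langle p\cdot z\rangle^2=\kappa\bigl((p\cdot z)^2\bigr)+\tr(MZ)+\tr(J^2).
\]
The quantity $\tr(PZ)=\langle P[z]\rangle$ depends on $s$ through $P$, through the weights, and through $z$. Differentiating the weights multiplies them by $\frac12P^{-1}[p]$, and $\dot z=\frac12\dot\eta p$. The three contributions give
\[
2\,\frac{\dd}{\dd s}\tr(PZ)=\tr(MZ)+\Bigl(\kappa\bigl(P^{-1}[p]\,P[z]\bigr)+2|J|^2\Bigr)+2\tr(DJ).
\]
By Lagrange's identity for the vectors $P^{-1/2}p$ and $P^{1/2}z$, the quartic form $P^{-1}[p]\,P[z]-(p\cdot z)^2$ is a sum of squares of quadratic forms. So $\kappa$ is nonnegative on it, by Lemma~\ref{lem:cumulant}. We also have $\tr(J^2)\le|J|^2$. Subtracting the two formulas, we obtain
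\[
2\,\frac{\dd}{\dd s}\tr(PZ)-\Hess f(\eta,\zeta)\ge|J|^2+2\tr(DJ)=|J+D|^2-|D|^2.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:unique}
For each $\xi\in\R$ and $\sigma_1>\ep I$, there is exactly one extremal with $\sigma(1)=\sigma_1$. It depends smoothly on $(\sigma_1,\xi)$.
\end{proposition}

\begin{proof}
Fix $\xi$, and consider the map $\calP\to\calP$ given by
\[
P(0)\longmapsto A\coloneqq\sigma(1)-\ep I=\int_0^1P^{-1}\,\dd s.
\]

We first show that it is a local diffeomorphism. Let a prime denote a first variation of $P(0)$, put $\eta=\sigma'$, and suppose that $\eta(1)=0$. From \eqref{eq:ODE} we get $P'=-P\dot\eta P$ and
\[
\frac{\dd}{\dd s}\tr(P'\eta)=\Hess f(\eta,0)-|D|^2.
\]
Now integrate Lemma~\ref{lem:key} with $\zeta=0$. Both $\eta$ and $Z$ vanish at the two ends, so $J+D=0$ for all $s$. Since $J=\frac12P^{-1/2}M\eta P^{1/2}$, this is a homogeneous linear equation of first order for $\eta$. From $\eta(0)=0$ we conclude that $\eta=0$, and hence $P'(0)=0$.

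Next we show that the map is proper. There is a constant $C$, independent of $P(0)$, with $|P(s)-P(0)|\le C$. Let $e$ be a unit eigenvector of $P(0)$ with eigenvalue $\lambda$. Then
\[
\lambda P(s)^{-1}e=e-P(s)^{-1}(P(s)-P(0))e,
\]
and integration gives $\lambda|Ae|\le1+C\tr A$. Moreover,
\[
\tr A\ge n\int_0^1(\det P)^{-1/n}\,\dd s\ge c\,(\det P(0))^{-1/n}
\]
for a constant $c>0$. So if $A$ stays in a compact subset of $\calP$, then $P(0)$ does too.

A proper local diffeomorphism of the convex set $\calP$ to itself is a covering map, hence a diffeomorphism. Smoothness in $\xi$ follows from the implicit function theorem.
\end{proof}

Let $\ell(\sigma_1,\xi)$ be the $\xi$-length of this extremal, and put $\Pi\coloneqq\nabla_{\sigma_1}\ell$. We also set $\ell(\ep I,\xi)=0$. By uniqueness, $\ell$ has period $1$ in $\xi$.

\begin{theorem}\label{thm:Hess}
We have $\Pi\in\calP$ and $\det(n\Pi)=F(\sigma_1,\xi)$. For a symmetric matrix $E$ and $\zeta\in\R$,
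\begin{equation}\label{eq:Hess}
\Hess\ell(E,\zeta)\le2\,\bigl\langle\Pi[\zeta v+\tfrac12Ep]\bigr\rangle,
\end{equation}
where the average is taken at $(\sigma_1,\xi)$.
\end{theorem}

\begin{proof}
Along the extremal, $\log\det\dot\sigma+f$ has the constant value $S\coloneqq n\log\ell$. In particular,
\[
S=\int_0^1(\log\det\dot\sigma+f)\,\dd s,
\]
and \eqref{eq:ODE} is the Euler--Lagrange equation of this integral. Its first variation gives $\nabla_{\sigma_1}S=P(1)$. Thus $n\Pi=\ell P(1)$, which proves the first two assertions.

Now move $(\sigma_1,\xi)$ along a straight line with velocity $(E,\zeta)$. Denote derivatives along this line by primes, and put $\eta=\sigma'$. Since $\sigma''$ vanishes at $s=0$ and $s=1$, it does not contribute to the second variation, and
\[
S''=\int_0^1\bigl(\Hess f(\eta,\zeta)-|D|^2\bigr)\,\dd s.
\]
Differentiating the identity $\log\det\dot\sigma+f=S$ gives $\tr(D+J)=S'$ for every $s$. Hence $|J+D|^2\ge(S')^2/n$, and Lemma~\ref{lem:key} implies
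\[
\frac{n\ell''}{\ell}=S''+\frac{(S')^2}n\le2\tr(PZ)\Big|_{s=0}^{s=1}.
\]
At $s=0$ we have $Z=\zeta^2\langle v\,{}^tv\rangle$, which is positive semidefinite by \eqref{eq:F2}. Dropping this term gives \eqref{eq:Hess}.
\end{proof}

\begin{corollary}\label{cor:length}
\leavevmode
\begin{itemize}
\item[$(1)$] An increasing path from $\sigma_1$ to $\sigma_2$, where $\sigma_1=\ep I$ or $\sigma_1>\ep I$, has $\xi$-length at most $\ell(\sigma_2,\xi)-\ell(\sigma_1,\xi)$.
\item[$(2)$] Let $w$ be a positive continuous function on $(0,\infty)$. Suppose that $F(\sigma,\xi)\le\prod_iw(\lambda_i(\sigma))$ along an initial segment of an extremal, where $\lambda_i(\sigma)$ are the eigenvalues. If the segment ends at $\sigma_*$, then its $\xi$-length is at most
\[
\prod_{i=1}^n\Bigl(\int_0^{\lambda_i(\sigma_*)}w(\lambda)\,\dd\lambda\Bigr)^{1/n}.
\]
\end{itemize}
\end{corollary}

\begin{proof}
(1) By the arithmetic--geometric mean inequality, $\tr(\Pi\dot\sigma)\ge(F\det\dot\sigma)^{1/n}$. We integrate this along the path, using $\ell\ge0$ when $\sigma_1=\ep I$.

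(2) By Rellich's theorem \cite[II.6]{Kato}, the eigenvalues $\lambda_i(s)$ and an orthonormal eigenbasis of $\sigma(s)$ can be chosen analytic in $s$. The diagonal entries of $\dot\sigma$ in this basis are the $\dot\lambda_i$. So $\det\dot\sigma\le\prod_i\dot\lambda_i$ by Hadamard's inequality, and H\"older's inequality gives the claim.
\end{proof}

\section{Comparison at the cusp}\label{sec:cusp}

We keep the notation of the previous section.

\begin{theorem}\label{thm:half}
Let $\varphi\colon[0,\infty)\to(0,1]$ be continuous, with
\[
N\coloneqq\int_0^\infty(1-\varphi(r))\,r^{-3/2}\,\dd r<\infty.
\]
Suppose that
\begin{equation}\label{eq:hyp}
\vartheta(I+E)\le\vartheta(I)\prod_{i=1}^n\varphi(\lambda_i(E))\qquad\text{for all }E\in\calP.
\end{equation}
Then $u\ge\sqrt b\,N$.
\end{theorem}

For $n=1$ and $\varphi(r)=\vartheta(1+r)/\vartheta(1)$, this is the inequality $\E X^2\ge\E|X|$ mentioned in the introduction.

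For the proof, let $\delta>0$ be small and take
\[
\ep=\delta^4,\qquad\rho=\delta^{1/(n+1)},\qquad R=\delta^{-2}.
\]
All asymptotic notation refers to $\delta\to0$. Constants may depend on $L$ and $\varphi$, but not on $\delta$ or $\xi$. On the ball $K=\{\sigma:|\sigma-RI|\le R/4\}$, define
\[
\Phi(\sigma,\xi)\coloneqq\ell(\sigma,\xi)-\frac\omega n\tr\sigma-R^{-3/2}|\sigma-RI|^2,\qquad
\beta(\xi)\coloneqq\max_{\sigma\in K}\Phi(\sigma,\xi).
\]
We estimate $\beta(0)-\beta(\delta)$ from both sides.

\begin{lemma}\label{lem:upper}
For each $\xi$, the maximum is attained at a unique point, and this point is $RI+O(R^{3/4})$. Moreover,
\[
\beta(0)-\beta(\delta)\le u\omega\,\delta+o(\delta).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:F1}, \eqref{eq:Fbounds} and Lemma~\ref{lem:crude}, we have $F(\sigma,\xi)\le\prod_i\omega\,\theta(c\lambda_i(\sigma))$ for some $c>0$. The function $\theta-1$ is integrable on $(0,\infty)$. So Corollary~\ref{cor:length}\,(2) gives
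\[
\ell(\sigma,\xi)\le\frac\omega n\tr\sigma+O(1).
\]
On the other hand, $F(\lambda I,\xi)^{1/n}$ tends to $\omega$ exponentially fast as $\lambda\to\infty$. Applying Corollary~\ref{cor:length}\,(1) to the segment from $I$ to $RI$, we get $\ell(RI,\xi)\ge\omega R-O(1)$. It follows that every maximizer is $RI+O(R^{3/4})$. In particular, it is interior to $K$, and at this point
\begin{equation}\label{eq:Pi}
\Pi=\frac\omega nI+O(R^{-3/4}).
\end{equation}

For $\sigma\ge RI/2$, the terms of \eqref{eq:F1} with $k\ne0$ are exponentially small. Let $C_0$ be the covariance matrix of $v\in L$ under the weights $e^{-|v|^2/2}$, so that $\tr C_0=nu$. In this region, \eqref{eq:Hess} gives, for some $c>0$,
\begin{equation}\label{eq:Hessfar}
\Hess\ell(E,\zeta)\le2\zeta^2\tr(\Pi C_0)+O(e^{-cR})\,(\zeta^2+|E|^2)\tr\Pi.
\end{equation}
Note that $\tr\Pi$ is the derivative of $\ell$ in the direction $I$. Take $(E,\zeta)=(I,0)$ in \eqref{eq:Hessfar}. Gronwall's inequality gives $\tr\Pi(\sigma)\le2\tr\Pi(\sigma-rI)$ for $\sigma\in K$ and $0\le r\le1$. Integrating over $r$, we find $\tr\Pi\le2\ell=O(R)$ on $K$.

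For small $\delta$, we therefore have on $K$
\[
\Hess\Phi(E,\zeta)\le\bigl(2\tr(\Pi C_0)+o(1)\bigr)\zeta^2-R^{-3/2}|E|^2.
\]
So the maximizer $\sigma_1(\xi)$ is unique and depends smoothly on $\xi$. By \eqref{eq:Pi},
\[
\beta''(\xi)=\Hess\Phi(\sigma_1'(\xi),1)\le2u\omega+o(1).
\]
Since $\beta(0)=\beta(1)$, we obtain $\beta(\xi)\ge\beta(0)-(u\omega+o(1))\,\xi(1-\xi)$ for $0\le\xi\le1$.
\end{proof}

\begin{lemma}\label{lem:lower}
We have $\beta(0)-\beta(\delta)\ge hN\delta-o(\delta)$.
\end{lemma}

\begin{proof}
Let $\sigma_1$ be the maximizer for $\xi=\delta$, and consider the extremal from $\ep I$ to $\sigma_1$ for this value of $\xi$. Let $\sigma_*$ be the point on it whose largest eigenvalue is $\rho$. Write $\lambda_1,\dots,\lambda_n$ for the eigenvalues of $\sigma_*$, and put
\[
G\coloneqq\prod_{i=1}^n\bigl(2\sqrt{\lambda_i}\bigr)^{1/n}.
\]
Splitting the extremal at $\sigma_*$, we write $\ell(\sigma_1,\delta)=\ell_1+\ell_2$.

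We begin with $\ell_1$. Suppose that $\sigma\le\rho I$, and consider a term of the sum in \eqref{eq:F2} with $x\neq0$. It is at most $e^{-|x|^2/(8\rho)-|v|^2/2}$ if $\delta|v|\le|x|/2$, and at most $e^{-|x|^2/(16\delta^2)-|v|^2/4}$ otherwise. The terms with $x=0$ add up to $\vartheta(I+\delta^2\sigma^{-1})\ge1$. Hence \eqref{eq:hyp} gives
\[
F(\sigma,\delta)\le\bigl(1+O(e^{-c/\rho})\bigr)\prod_{i=1}^n\frac{h\,\varphi(\delta^2/\lambda_i(\sigma))}{\sqrt{\lambda_i(\sigma)}}.
\]
The substitution $r=\delta^2/\lambda$ shows that
\[
\int_0^{\lambda_i}\frac{\varphi(\delta^2/\lambda)}{\sqrt\lambda}\,\dd\lambda=2\sqrt{\lambda_i}-\delta N_i,
\qquad N_i\coloneqq\int_{\delta^2/\lambda_i}^\infty(1-\varphi(r))\,r^{-3/2}\,\dd r\ge0.
\]
By Corollary~\ref{cor:length}\,(2) and the superadditivity of the geometric mean,
\begin{equation}\label{eq:l1}
\ell_1\le hG-h\delta\min_iN_i+o(\delta).
\end{equation}
We now distinguish two cases.

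\emph{Case 1: $hG>\omega\rho/(2n)$.} Since every $\lambda_i$ is at most $\rho$, we have $\lambda_i\ge c\rho^{n+1}=c\delta$ for all $i$. Thus $\min_iN_i=N-o(1)$. By \eqref{eq:F2}, $F(\sigma,0)\ge h^n(\det\sigma)^{-1/2}$. The path from $\ep I$ to $\sigma_*$ along which $\sigma^{1/2}$ is affine therefore has $0$-length at least
\[
h\prod_{i=1}^n\bigl(2\sqrt{\lambda_i}-2\sqrt\ep\bigr)^{1/n}=hG-O(\delta^{3/2}).
\]
The second part of the extremal has $0$-length at least $\ell_2$, by \eqref{eq:Fbounds}. Corollary~\ref{cor:length}\,(1) and \eqref{eq:l1} then give
\[
\beta(0)-\beta(\delta)\ge\ell(\sigma_1,0)-\ell(\sigma_1,\delta)\ge hN\delta-o(\delta).
\]

\emph{Case 2: $hG\le\omega\rho/(2n)$.} Translate the second part of the extremal by $\ep I-\sigma_*$. The result is an increasing path from $\ep I$ to $\sigma_2\coloneqq\sigma_1-\sigma_*+\ep I\in K$. Its $0$-length is at least $\ell_2$, by \eqref{eq:Fbounds} and the monotonicity of $F(\cdot,0)$. We have $\tr\sigma_1-\tr\sigma_2\ge\rho-\ep$. Also, the last term of $\Phi$ changes by $O(R^{-3/4})=o(\delta)$ between $\sigma_1$ and $\sigma_2$. Using \eqref{eq:l1}, we get
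\[
\beta(0)-\beta(\delta)\ge\Phi(\sigma_2,0)-\Phi(\sigma_1,\delta)\ge\frac{\omega\rho}n-\ell_1-o(\delta)\ge\frac{\omega\rho}{2n}-o(\delta).
\]
This suffices because $\rho/\delta\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Lemmas~\ref{lem:upper} and \ref{lem:lower} give $u\omega\ge hN$, and $h/\omega=\sqrt b$.
\end{proof}

\section{The secrecy function}\label{sec:secrecy}

\subsection{The theta function of a stable lattice}

We use the following standard facts \cite{St,Gr}, which are also recalled in \cite[Section 2]{RS24}. The stable lattices of a given rank form a compact set, and this set is preserved by duality. Every lattice $\Gamma$ has a \emph{canonical filtration}
\[
0=\Gamma_0\subset\Gamma_1\subset\dots\subset\Gamma_r=\Gamma
\]
by primitive sublattices. Each quotient $\Gamma_j/\Gamma_{j-1}$, realized by orthogonal projection, has the form $\sqrt{t_j}\,\Lambda_j$, where $\Lambda_j$ is stable and $t_1<\dots<t_r$. By Poisson summation, translating a lattice does not increase the sum of a Gaussian over it. Hence
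\begin{equation}\label{eq:filtration}
\Theta_\Gamma(1)\le\prod_{j=1}^r\Theta_{\Lambda_j}(t_j).
\end{equation}

\begin{definition}
For $3<a<\pi$, we set
\[
\theta_a(y)\coloneqq1+\frac{e^{-a(y-1)}}{4a-1}\quad(y\ge1),\qquad
\theta_a(y)\coloneqq y^{-1/2}\theta_a(1/y)\quad(0<y<1).
\]
\end{definition}

\begin{lemma}\label{lem:barrier}
The function $s\mapsto\log\theta_a(e^s)$ is continuously differentiable and convex.
\end{lemma}

\begin{proof}
Put $u_a(y)=-2y\theta_a'(y)/\theta_a(y)$. For $y>1$,
\begin{equation}\label{eq:ua}
u_a(y)=2ay\Bigl(1-\frac1{\theta_a(y)}\Bigr).
\end{equation}
This tends to $1/2$ as $y\to1$, and its logarithmic derivative is $1/y-a/\theta_a(y)<0$. For $y<1$ we have $u_a(y)=1-u_a(1/y)$. So $u_a$ is continuous and decreasing on $(0,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
Fix $3<a<\pi$ and a positive integer $n_0$. Let $\mu$ be the supremum of
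\[
\frac1n\log\Theta_\Lambda(y)-\log\theta_a(y)
\]
over all $y>0$ and all stable lattices $\Lambda$ of rank $n\le n_0$. We show that $\mu\le0$. The theorem then follows by letting $a\to\pi$.

Suppose that $\mu>0$. The expression tends to $0$ as $y\to\infty$, uniformly in $\Lambda$, by Lemma~\ref{lem:crude}. By \eqref{eq:Poisson}, it is invariant under $(\Lambda,y)\mapsto(\Lambda^*,1/y)$. So the supremum is attained at some stable $\Lambda$, of rank $n$ say, and some $y=b\ge1$.

We claim that
\begin{equation}\label{eq:spectral}
\Theta_\Lambda(Y)\le e^{n\mu}\prod_{i=1}^n\theta_a(y_i)
\end{equation}
for every $Y\in\calP$ with eigenvalues $y_1\le\dots\le y_n$. Take the canonical filtration of $\Gamma=Y^{1/2}\Lambda$. List its numbers $t_j$ as $\tau_1\le\dots\le\tau_n$, repeating each according to the rank of $\Lambda_j$. By \eqref{eq:filtration} and the definition of $\mu$,
\[
\Theta_\Lambda(Y)\le e^{n\mu}\prod_{i=1}^n\theta_a(\tau_i).
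\]
If $k$ is the rank of some $\Gamma_j$, then $\tau_1\cdots\tau_k$ is the squared covolume of $\Gamma_j$. Since $\Lambda$ is stable, this gives
\[
\sum_{i\le k}\log\tau_i\ge\sum_{i\le k}\log y_i,
\]
with equality for $k=n$. Between two consecutive such ranks, the left side is affine in $k$ and the right side is convex. So the inequality holds for all $k$, that is, $(\log\tau_i)$ is majorized by $(\log y_i)$. Lemma~\ref{lem:barrier} and Karamata's inequality prove \eqref{eq:spectral}.

Now take $L=\sqrt{2\pi b}\,\Lambda$, so that $\vartheta(Y)=\Theta_\Lambda(bY)$. Equality holds in \eqref{eq:spectral} at $Y=bI$. Therefore \eqref{eq:hyp} holds with
\[
\varphi(r)=\frac{\theta_a(b(1+r))}{\theta_a(b)}=1-q\,(1-e^{-abr}),\qquad q\coloneqq1-\frac1{\theta_a(b)}>0.
\]
For this function, $N=2q\sqrt{\pi ab}$. Since $b$ is a critical point of the expression that defines $\mu$, we also have $u=u_a(b)=2abq$ by \eqref{eq:ua}. Theorem~\ref{thm:half} now gives
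\[
2abq\ge2bq\sqrt{\pi a},
\]
which contradicts $a<\pi$.
\end{proof}

\subsection{Unimodular lattices}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) By \eqref{eq:Poisson} and Proposition~\ref{prop:convex}, the function $s\mapsto ns/4+\log\Theta_\Lambda(e^s)$ is even and convex. Hence $y^{n/4}\Theta_\Lambda(y)$ is nondecreasing for $y\ge1$. The lattice $\Lambda$ is stable, because the Gram determinants of its sublattices are positive integers. So Theorem~\ref{thm:mass} gives $\Theta_\Lambda(1)\le H^n$. Together with $\Theta_\Lambda(y)\ge1$, these two facts yield
\[
\frac{\Theta_\Lambda(1)}{\Theta_\Lambda(y)}\le\min\{y^{1/4},H\}^n\qquad(y\ge1).
\]
This is the first inequality.

The case $\Lambda=\Z$ shows that $\gamma$ is nondecreasing on $[1,H^4]$, and it clearly decreases afterwards. Since $H^4=1.3933\ldots$ and $\theta(H^4)<1.02513$, its maximum is
\[
\gamma(H^4)=\frac H{\theta(1)}\,\theta(H^4)<1.0252.
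\]

(2) By symmetry, we may assume that $y=e^s$ with $s>0$. Put $m=\min\{s,1/3\}$.

First we bound $\gamma$. The even function $g(s)=s/4+\log\theta(e^s)$ satisfies, for $s\ge0$,
\[
g''(s)\le2\sum_{j\ge1}(x_j^2-x_j)e^{-x_j},\qquad x_j=\pi j^2e^s.
\]
The function $(x^2-x)e^{-x}$ decreases for $x\ge3$. So the right side is largest at $s=0$, where it is less than $0.6$. Since $\gamma$ decreases beyond $s=4\log H<1/3$, we obtain
\begin{equation}\label{eq:gamma}
\log\gamma(y)\le0.3\,m^2.
\end{equation}

Next we treat $E_8$. Let $\lambda$ be the modular lambda function evaluated at $iy$, and put $\chi=1-2\lambda$. We use the classical formulas (see \cite{BB,CS})
\[
\Theta_{E_8}=\theta^8\,(1-\lambda+\lambda^2),\qquad
\frac{\dd\lambda}{\dd y}=-\pi\lambda(1-\lambda)\,\theta^4,\qquad
\lambda|_{y=1}=\frac12.
\]
They give $\Xi_{E_8}(1)/\Xi_{E_8}(y)=1+\chi^2/3$ and
\[
\frac{\dd\chi}{\dd s}=\frac\pi2\,y\,\theta(y)^4\,(1-\chi^2)\ge\frac\pi2\,\theta(1)^4\,(1-\chi^2)\ge2(1-\chi^2).
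\]
Hence $\chi\ge\tanh2m\ge3m\tanh(2/3)\ge\sqrt3\,m$, and
\[
\log\frac{\Xi_{E_8}(1)}{\Xi_{E_8}(y)}\ge\log(1+m^2)\ge\frac{17}{18}m^2.
\]

The secrecy function is multiplicative under orthogonal sums. For $\Lambda'=\Lambda\oplus E_8^{\oplus k}$ with $k\ge n/3$, part (1) and \eqref{eq:gamma} therefore give
\[
\log\frac{\Xi_{\Lambda'}(y)}{\Xi_{\Lambda'}(1)}\le\Bigl(0.3\,n-\frac{17}{18}k\Bigr)m^2<0.\qedhere
\]
\end{proof}

\end{document}
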